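# Crystallisation and Point Defects in Tight Binding Models for Covalent Insulators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove crystallisation in three dimensions for classical nuclei bound by quantum electrons. We consider an open set of two-centre $sp^3$ tight binding models with exponential hopping, a radial pair repulsion and weak electron–electron interaction. The diamond lattice minimises the Born–Oppenheimer energy per atom among all arrangements of the nuclei in $\mathbb R^3$, and it is the only periodic minimiser. The excess energy of any configuration controls its squared local distance from diamond. No reference lattice, spectral gap, hard core or angular potential is assumed. As an application, we obtain point defects as thermodynamic limits of global supercell minimisers.

## 1. Introduction

In a tight binding model the electrons occupy a few orbitals on each atom, and the nuclei move on the energy surface obtained by placing the electrons in their ground state. It is the simplest quantum description in which covalent bonds form and break, and it has long been used to study tetrahedral solids such as diamond and silicon [1, 25, 27].

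The mathematical theory of defects in these models [6, 7, 23, 24] begins after the crystal has formed. Ortner and Thomas [23], whose paper is our starting point, fix a periodic host, assume that it is stable and insulating, and study local minimisers among its finite energy displacements. This leaves a prior question: does a tight binding model have such a host as its ground state when the nuclei may go anywhere? This is an instance of the crystallisation conjecture [4].

For classical potentials, crystallisation in the plane is known for the triangular lattice [16, 26] and, with angular terms, for the honeycomb lattice [10, 12, 19]. Universal optimality is known in dimensions 8 and 24 [8], and planar results for completely monotone and Coulomb interactions were announced in 2026 [20, 22]. In three dimensions, Flatley and Theil [13] obtain the face-centred cubic lattice from two- and three-body potentials.

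Less is known when the forces come from quantum electrons. Blanc and Le Bris [3] treat a one-dimensional model of Thomas–Fermi type. Kennedy and Lieb [17, 18] and Frank and Lieb [14] prove periodicity when the lattice or the bond graph is prescribed. To our knowledge, no earlier theorem covers an electronic structure model with unconstrained nuclei in dimension greater than one.

### Summary of Results

*Crystallisation.* The simplest model covered has one $s$ and three $p$ orbitals per atom, hopping $Ae^{-r}$ between $sp^3$ hybrids, and pair repulsion $Be^{-\kappa r}$ with $1<\kappa\le 4/3$. We show that its ground state is diamond whenever $B/A$ is large. All cohesion and all angular stiffness come from the electrons. The result persists under small changes of every Slater–Koster parameter and under weak electron–electron interactions (Theorem 2.1).

*Point Defects.* We add or remove one atom in a large supercell and minimise globally. The distortion of the minimisers stays bounded and does not disappear. Along a subsequence they converge to a crystal with a point defect which, for non-interacting electrons, is stable against every finite rearrangement of the nuclei (Theorem 2.3).

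*Energy Locality without a Gap.* A sharp trace inequality forces tetrahedral bonding, but it does not distinguish diamond from other tetrahedral networks. To select diamond we need local site energies, although a general configuration has no gap. We obtain them by coupling the system to its particle–hole conjugate. The coupling opens a gap for every configuration, can only lower the energy, and vanishes on diamond.

Several ingredients have precedents. Concavity bounds on the band energy are used in [17], and the matrix second moment appears as an approximation in [5]. Doubling a fermion system is a device of Hastings [15]. The separation into regular and defective atoms and the resummation of long-range terms follow the strategy of Theil [26]. The cancellation of the linear term is a version, without a reference lattice, of the one in [11].

### Notation

A *configuration* is a locally finite set $X\subset\mathbb R^3$ of atoms. We write $r_{xy}=|y-x|$, $\nu_{xy}=(y-x)/r_{xy}$ and $\hat\xi=\xi/|\xi|$. Balls $B_r(x)$ are open and $B_r=B_r(0)$.

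For $4\times4$ matrices, $\operatorname{tr}$, $|\cdot|$ and a colon denote the trace, the Frobenius norm and the Frobenius product. An operator $T$ on $\ell^2(X;\mathbb C^4)$ has blocks $T_{xy}$, trace $\operatorname{Tr}T$ and modulus $|T|=(T^*T)^{1/2}$. Its second quantisation, including both spin states, is $\mathrm d\Gamma(T)$.

## 2. Results

### 2.1. The Diamond Lattice

Let $\nu_1,\dots,\nu_4$ be the vectors $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$ divided by $\sqrt3$. Let $\mathbb L$ be the lattice generated by their differences. The diamond lattice is
$$\Lambda=\mathbb L\cup(\mathbb L+\nu_1).$$
Its shortest distances are $1$, $r_2=\sqrt{8/3}=1.632\ldots$, $r_3=\sqrt{11/3}=1.914\ldots$ and $\sqrt{16/3}$.

For a bond length $a$ close to $1$ and $x\in X$, the *local distance from diamond* is
$$\mathsf d_x(X)=\min\Big\{1,\ \inf_{Q,\iota}\ \max_{\ell\in\Lambda\cap B_2}|\iota(\ell)-x-aQ\ell|\Big\}.$$
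Here $Q\in O(3)$, and $\iota\colon\Lambda\cap B_2\to X\cap B_2(x)$ runs over bijections with $\iota(0)=x$. If there is no such bijection, $\mathsf d_x=1$.

### 2.2. Tight Binding Hamiltonian

The one-electron Hamiltonian on $\ell^2(X;\mathbb C^4)$ has blocks $H(X)_{xy}=h(y-x)$, with the usual two-centre symmetries [25].

**(TB)** The map $h\colon\mathbb R^3\to\mathbb R^{4\times4}$ satisfies $h(-\xi)=h(\xi)^T$ and $h(Q\xi)=(1\oplus Q)h(\xi)(1\oplus Q)^T$ for all $Q\in O(3)$.

For finite $X$, the Hamiltonian on fermionic Fock space is
$$\mathbb H(X)=\mathrm d\Gamma(H(X))+\frac12\sum_{x,y}U(r_{xy})(n_x-4)(n_y-4)+\frac12\sum_{x\ne y}\phi(r_{xy}),$$
where $n_x$ is the number of electrons on $x$.

The *energy* $E(X)$ is the lowest eigenvalue of $\mathbb H(X)$ with exactly $4\,\#X$ electrons. The *grand potential* $G(X)\le E(X)$ is its lowest eigenvalue on the whole Fock space. If $U=0$, we recover the linear tight binding model at zero Fermi-temperature and chemical potential $0$:
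$$G(X)=\operatorname{Tr}\mathfrak g(H(X))+\frac12\sum_{x\ne y}\phi(r_{xy}),\qquad \mathfrak g(z)=2\min\{z,0\}.\tag{2.1}$$

### 2.3. Covalent Models

The $sp^3$ hybrid in the unit direction $\nu$ is $|\nu\rangle=\frac12(1,\sqrt3\,\nu)\in\mathbb R^4$. Since $\langle\nu|\nu'\rangle=\frac14(1+3\nu\cdot\nu')$, two hybrids are orthogonal exactly at the tetrahedral angle. Hopping of amplitude $g$ between hybrids that point at each other is described by
$$h_g(\xi)=-g(|\xi|)\,|\hat\xi\rangle\langle-\hat\xi|,\qquad h_g(0)=0.$$

Fix $\kappa\in(1,2)$. Let $\chi$ be the fourth power of a smooth non-increasing function equal to $1$ on $[0,1.62]$ and to $0$ on $[1.63,\infty)$. For $q\ge1$ put
$$t(r)=e^{-q(r-1)},\qquad \tau=t(r_3)^{\kappa/2}.$$
For $f\in C^3(\mathbb R^3\setminus\{0\})$, let $\|f\|_*$ be the largest of $|f(0)|$ and
$$\sup_{\xi\neq0}\ e^{|\xi|}\min\{1,|\xi|\}^i\,|\nabla^if(\xi)|,\qquad 0\le i\le3.$$
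Radial functions are regarded as functions on $\mathbb R^3$.

**(COV)** $\quad\|h-h_{\chi t}\|_*<\tau,\qquad\|U\|_*<\tau,\qquad\|\phi-\tfrac2\kappa t^\kappa\|_*<\tau^2.$

This is an open condition. It allows $\pi$-hopping, different $s$ and $p$ on-site energies, infinite-range hopping and a Hubbard term.

*Remark 1 (Pure Exponentials).* We have $\|h_t-h_{\chi t}\|_*\le Cq^3e^{-0.62q}$, while $\tau\ge e^{-0.61q}$ if $\kappa\le4/3$. For these $\kappa$ and large $q$, the model $h=h_t$, $\phi=\frac2\kappa t^\kappa$, $U=0$ therefore satisfies (COV). After a change of units, it is the model in the introduction with $q=\log(\kappa B/2A)/(\kappa-1)$.

### 2.4. Main Results

#### 2.4.1. Crystallisation

**Theorem 2.1 (Crystallisation).** *For each $\kappa\in(1,2)$ there is $q_0$ with the following property. If $q\ge q_0$ and* (TB), (COV) *hold, then there are $a$ with $|a-1|\le1/q$, $e_*\in\mathbb R$ and $c_0,C>0$ such that:*

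*(i) Every finite $X\subset\mathbb R^3$ satisfies*
$$E(X)\ \ge\ G(X)\ \ge\ e_*\,\#X+c_0\sum_{x\in X}\mathsf d_x(X)^2.\tag{2.2}$$

*(ii) Every finite $X\subset a\Lambda$ satisfies $E(X)\le e_*\,\#X+C\,\#\partial X$, where $\partial X$ is the set of atoms with a missing nearest neighbour.*

*(iii) The spectrum of $H(a\Lambda)$ does not meet $(-\frac12,\frac12)$.*

**Corollary 2.2 (Ground States).** *In the setting of Theorem 2.1:*

*(i) $e_*N\le\inf_{\#X=N}E(X)\le e_*N+CN^{2/3}$.*

*(ii) Let $X$ be finite, $\rho\ge1$ and $0<\varepsilon<1$. For all but $C\rho^7\varepsilon^{-2}(E(X)-e_*\#X)$ atoms $x$, there are $Q\in O(3)$ and an injection $\iota\colon\Lambda\cap B_{\rho+3}\to X$ with $|\iota(\ell)-x-aQ\ell|\le\varepsilon$ whose range contains $X\cap B_{a\rho}(x)$.*

*(iii) Every non-empty periodic configuration, with any period lattice and any number of atoms per cell, satisfies*
$$\liminf_{R\to\infty}\frac{E(X\cap B_R)}{\#(X\cap B_R)}\ge e_*.$$
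*Equality holds if and only if $X$ is congruent to $a\Lambda$.*

*Remark 2.* The periodicity and the band gap of the host, which are hypotheses in [23], are conclusions here. Inequality (2.2) is a global counterpart of the stability hypothesis made there.

#### 2.4.2. Point Defects

Let $L\in\mathbb N$ and let $\Omega_L$ be the cell of $aL\mathbb L$ obtained by dilating a fixed primitive cell. It contains $2L^3$ atoms of $a\Lambda$. For $aL\mathbb L$-periodic $X$, define the grand potential per cell by
$$G^L(X)=\lim_{n\to\infty}n^{-3}G(X\cap n\Omega_L).$$
The limit exists because $G$ is additive up to surface terms. For $m=\pm1$ we consider global minimisers
$$X_L\in\operatorname{argmin}\{G^L(X)\colon X\text{ is }aL\mathbb L\text{-periodic},\ \#(X\cap\Omega_L)=2L^3+m\}.\tag{2.3}$$

Suppose that $U=0$, that $X$ has positive minimal distance, and that $Y$ differs from $X$ in finitely many points. We then set
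$$\mathcal G(Y,X)=\lim_{R\to\infty}\big[G(Y\cap B_R)-G(X\cap B_R)\big].$$
This limit exists by Lemma B.1.

**Theorem 2.3 (Existence of Point Defects).** *In the setting of Theorem 2.1:*

*(i) For large $L$, problem (2.3) has a solution. Every solution has minimal distance at least $\frac12$ and satisfies*
$$\sum_{x\in X_L\cap\Omega_L}\mathsf d_x(X_L)^2\le C,\qquad\max_{x}\mathsf d_x(X_L)\ge c,$$
*with $c,C>0$ independent of $L$.*

*(ii) After translations, a subsequence converges locally to a configuration $\overline X$ with $0<\sum_{x\in\overline X}\mathsf d_x(\overline X)^2<\infty$.*

*(iii) If $U=0$, then $\mathcal G(Y,\overline X)\ge0$ whenever $Y$ is obtained from $\overline X$ by moving finitely many atoms to arbitrary new positions.*

*Remark 3.* The weak limit results of [23] assume bounded displacements, uniform non-interpenetration, and a chemical potential that stays away from the spectrum. Theorem 2.3 proves the analogues of the first two conditions and does not need the third.

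## 3. Conclusions

For an open set of tight binding models, a three-dimensional insulating crystal and its point defects arise from energy minimisation alone.

The threshold $q_0$ is not explicit and the neighbourhood in (COV) is small, so fitted parameters for carbon or silicon are not covered. For finite clusters we prove local order around almost every atom, but not that the cluster is a single grain. We do not identify the core of the defect in Theorem 2.3 or prove that it is unique. Unscreened Coulomb interactions and positive nuclear temperature would require further ideas.

## 4. Proofs

A configuration is *separated* if all its distances are at least $\frac12$. Until Step 3 of §4.2.1, $X$ is finite and separated unless stated otherwise, and $N=\#X$. Generic constants do not depend on $X$, $q$ or the model within (COV), and $q$ is large.

For the moment, $a$ is any number such that $s:=t(a)\in[0.9,1.1]$. In particular $|a-1|\le1/q$.

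Fix a smooth non-decreasing function $\vartheta$ with $\vartheta(z)\le z$, equal to $z$ for $z\le2$ and constant for $z\ge3$. Set
$$t_0=\chi\,\vartheta(t),\qquad k_{xy}=t_0(r_{xy})/s,\qquad K_{xy}=-k_{xy}|\nu_{xy}\rangle\langle\nu_{yx}|$$
for $x\neq y$, with $k_{xx}=0$ and $K_{xx}=0$. Then $\|K\|\le C$ and $K$ has range at most $1.63$.

If $X\subset a\Lambda$, the four hybrids along the lattice bonds of an atom form an orthonormal basis. The operator $-K$ exchanges the two hybrids of each bond. It annihilates the *dangling* hybrids, which point at missing atoms. Thus $1-K^2$ is the projection onto the dangling hybrids.

### 4.1. Preliminaries

#### 4.1.1. Tetrahedral Bonding

Define
$$M_x=(K^2)_{xx}=\sum_yk_{xy}^2|\nu_{xy}\rangle\langle\nu_{xy}|,\qquad\Delta_x=\sum_yk_{xy}^\kappa-\operatorname{tr}M_x^{\kappa/2},$$
$$\varepsilon_x^2=\operatorname{tr}[(K^2-1)^2]_{xx}+\Delta_x,\qquad\mathcal A=\sum_x\varepsilon_x^2.$$
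We call $x$ and $y$ *bonded* if $k_{xy}\ge\frac12$.

**Lemma 4.1 (Trace Inequality).** *We have $\Delta_x\ge0$ and, for some $c_1\in(0,1)$,*
$$-\operatorname{Tr}|K|+\frac1\kappa\sum_{x,y}k_{xy}^\kappa\ \ge\ -4\frac{\kappa-1}{\kappa}N+2c_1\mathcal A.\tag{4.1}$$
*There is $\varepsilon_0>0$ such that, if $\varepsilon_x\le\varepsilon_0$, exactly four atoms are bonded to $x$. For distinct such atoms $y,y'$,*
$$k_{xy}=1+O(\varepsilon_x),\qquad r_{xy}=a+O(\varepsilon_x),\qquad\nu_{xy}\cdot\nu_{xy'}=-\tfrac13+O(\varepsilon_x).$$
*All other atoms $y$ satisfy $k_{xy}^\kappa\le C\varepsilon_x^2$.*

*Proof.* Take negative powers of $M_x$ on its range. Then $\Delta_x$ is the sum, over $y$ with $k_{xy}>0$, of
$$\Delta_{xy}=k_{xy}^\kappa-k_{xy}^2\langle\nu_{xy}|M_x^{\kappa/2-1}|\nu_{xy}\rangle.$$
Testing $M_x\ge k_{xy}^2|\nu_{xy}\rangle\langle\nu_{xy}|$ with $M_x^{-1}|\nu_{xy}\rangle$ gives $\langle\nu_{xy}|M_x^{-1}|\nu_{xy}\rangle\le k_{xy}^{-2}$. Jensen's inequality for $z^{1-\kappa/2}$ then gives $\Delta_{xy}\ge0$.

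Jensen's inequality in a basis that diagonalises every $M_x$ gives $\operatorname{Tr}|K|^\kappa\le\sum_x\operatorname{tr}M_x^{\kappa/2}$. On bounded sets we also have
$$\tfrac1\kappa|z|^\kappa+\tfrac{\kappa-1}\kappa-|z|\ge c(z^2-1)^2.$$
Summing this over the $4N$ eigenvalues of $K$ proves (4.1).

Now let $\varepsilon_x$ be small. Since $|M_x-1|\le\varepsilon_x$,
$$0\le k_{xy}^\kappa-k_{xy}^2(1+O(\varepsilon_x))\le\varepsilon_x^2.$$
Because $\kappa<2$, this gives $k_{xy}^\kappa\le C\varepsilon_x^2$ if $k_{xy}<\frac12$, and $k_{xy}=1+O(\varepsilon_x)$ otherwise. In the second case $k_{xy}=e^{-q(r_{xy}-a)}$, so $r_{xy}=a+O(\varepsilon_x)$.

The identity $\operatorname{tr}M_x=4+O(\varepsilon_x)$ shows that there are four bonds. The square matrix $B$ whose columns are their hybrids satisfies $BB^T=1+O(\varepsilon_x)$. Hence $B^TB=1+O(\varepsilon_x)$, which gives the angles. ∎

#### 4.1.2. Rigidity of the Diamond Lattice

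The *neighbours* of $x$ are the other atoms in $B_{3/2}(x)$. Given $\eta>0$, we call $x$ *regular* if it has exactly four neighbours and no atom $y$ satisfies $1.65\le r_{xy}<r_3-\eta$. Otherwise $x$ is *defective*.

The *strain* of a regular atom with neighbours $y_1,\dots,y_4$ is
$$S(x)_{ij}=(y_i-x)\cdot(y_j-x)-a^2\nu_i\cdot\nu_j.$$
We set $S(x)=0$ at defective atoms. Let $\mathcal S=\sum_x|S(x)|^2$, and let $\mathcal D$ be the number of defective atoms. Since $S$ is bounded, Lemma 4.1 gives
$$\mathcal S\le C\mathcal A.\tag{4.2}$$

**Lemma 4.2 (Charts).** *There are absolute constants $\eta\in(0,0.01)$, $c_2>0$ and $C_2\geq1$ with the following property. Let $X$ be any configuration, $x\in X$, $|a-1|\le\eta/4$ and $\rho\ge1$. Suppose that all atoms in $B_{C_2\rho}(x)$ are regular with $|S|\le\delta\le c_2\rho^{-2}$. Then there are $Q\in O(3)$ and an injection $\iota\colon\Lambda\cap B_{\rho+3}\to X$ such that*
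$$\iota(0)=x,\qquad|\iota(\ell)-x-aQ\ell|\le C_2\rho^2\delta,$$
*and the range of $\iota$ contains $X\cap B_{a\rho}(x)$.*

We call $\iota$ a *chart* at $x$, and we fix this $\eta$ from now on.

*Proof.* Let $\mathcal T_y$ be the set of vectors from $y$ to its neighbours. Polar decomposition, applied to three of them, shows that $\mathcal T_y$ is within $O(\delta)$ of $aQ\{\nu_i\}$ for some $Q\in O(3)$. In particular, no other atom lies within distance $\frac12$ of $y$.

For neighbours $y,z$ it follows that $\mathcal T_z=-R_\theta\mathcal T_y+O(\delta)$. Here $R_\theta$ is a rotation about $z-y$ by a *twist* $|\theta|\le\pi/3$.

*Step 1: Twists are small.* The other neighbours of $y$ and the other neighbours of $z$ are at distances
$$\tfrac a3\sqrt{41-16\cos\alpha}+O(\delta),\qquad\alpha\in\{\theta\pm\tfrac\pi3,\ \theta+\pi\}.\tag{4.3}$$
These are at least $\frac53a-O(\delta)>1.65$. By regularity they are therefore at least $r_3-\eta$. Taking $|\alpha|=\pi/3-|\theta|$ gives $|\theta|\le C(\eta+\delta)$.

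Suppose that all twists near $y$ are at most $\theta_*$, where $\theta_*\ge\delta$. Consider a nearest-neighbour path $0=\ell_0,\dots,\ell_n$ in $\Lambda$ with $n\theta_*$ small. By induction it lifts to a path of neighbours $y=y_0,\dots,y_n$ with
$$y_i-y_{i-1}=aQ(\ell_i-\ell_{i-1})+O(i\theta_*).\tag{4.4}$$

*Step 2: Twists are $O(\delta)$.* Lift the hexagon with steps $\nu_1,-\nu_2,\nu_3,-\nu_1,\nu_2,-\nu_3$. Choose the starting atom and the labelling so that the second step is the given bond. For small $\eta$ and $c_2$, the lift ends within distance $\frac12$ of its start, so it is closed.

Its steps $b_1,\dots,b_6$ satisfy, cyclically,
$$|b_i|^2=a^2+O(\delta),\qquad b_i\cdot b_{i+1}=a^2/3+O(\delta).$$
For $1\le i,j\le3$ put $Z_{ij}=(b_i+b_{i+3})\cdot(b_j-b_{j+3})$. Expanding the products shows that
$$Z_{ii},\qquad Z_{12}+Z_{21},\qquad Z_{23}+Z_{32},\qquad Z_{13}-Z_{31}$$
are all $O(\delta)$. Since $\sum b_i=0$, each column of $Z$ sums to zero. Modulo $O(\delta)$ we obtain
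$$Z_{12}=-Z_{21}=Z_{31}=Z_{13}=-Z_{23}=Z_{32}=-Z_{12}.$$
Hence $Z=O(\delta)$.

The vectors $b_j-b_{j+3}$ are close to the basis $2aQ(\nu_1,-\nu_2,\nu_3)$, so $b_{i+3}=-b_i+O(\delta)$. It follows that $b_1\cdot b_3=-a^2/3+O(\delta)$ and $|b_1+b_2+b_3|^2=\frac{11}3a^2+O(\delta)$. Comparison with (4.3), where $\theta$ is already small, gives $\theta=O(\delta)$.

*Step 3: The chart.* Join $0$ to each $\ell\in\Lambda\cap B_{\rho+3}$ by a path of length at most $C\rho$. Let $\iota(\ell)$ be the endpoint of its lift from $x$. By (4.4), $\iota(\ell)=x+aQ\ell+O(\rho^2\delta)$. Thus $\iota$ is independent of the path, is injective, and maps neighbours to neighbours.

The covering radius of $\mathbb L$ is $2/\sqrt3<3/2$. Every atom in $B_{a\rho}(x)$ is therefore equal to, or a neighbour of, some $\iota(\ell)$ with $|\ell|<\rho+2$. Hence it lies in the range of $\iota$. ∎

The case $\rho=3$ and a count of the exceptional atoms give
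$$\sum_x\mathsf d_x^2\le C(\mathcal S+\mathcal D).\tag{4.5}$$
Conversely, if $\mathsf d_x$ is small, then $x$ is regular and $|S(x)|\le C\mathsf d_x$.

#### 4.1.3. Resummation of Site Energies

Put $\rho_j=(4^j+\frac16)^{1/2}$. Squared norms in $\Lambda$ lie in $\frac13\mathbb Z$. Hence, for a small constant $c_3$, a displacement of size at most $2c_3/\rho_j$ moves no point of $a\Lambda$ across a sphere $\partial B_{a\rho_i}$ with $i\le j$.

Let $F_x(X)$ be an $O(3)$-invariant function of $(X-x)\cap B_{a\rho_j}$. For $u\colon\Lambda\cap B_{\rho_j}\to\mathbb R^3$ with $u(0)=0$, set
$$\hat F(u)=F_0(\{a\ell+u(\ell)\}),\qquad\sigma(F)=\frac{d}{db}F_0(b\Lambda)\Big|_{b=a}.$$
Derivatives of $\hat F$ are measured with respect to $\|u\|_\infty$. Finally let $\Theta=\frac1{8a}\sum_x\operatorname{tr}S(x)$.

**Lemma 4.3 (Resummation).** *There is a set $X_j\subset X$ of regular atoms, independent of $F$, such that*
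$$\#(X\setminus X_j)\le C\rho_j^9(\mathcal S+\mathcal D).\tag{4.6}$$
*If the first and second derivatives of $\hat F$ are bounded by $A$ on $\{\|u\|_\infty\le c_3/\rho_j\}$, then*
$$\Big|\sum_{x\in X_j}\big(F_x-\hat F(0)\big)-\sigma(F)\Theta\Big|\le CA\rho_j^{10}\big(\mathcal S+\sqrt{\mathcal S\mathcal D}\big).$$

*Proof.* Write $\rho=\rho_j$ and $R=2C_2\rho$. Let $X_j$ consist of those $x$ for which all atoms in $B_{2C_2R}(x)$ are regular with $|S|\le c\rho^{-3}$. Chebyshev's inequality gives (4.6).

For small $c$, each $x\in X_j$ has a chart $\iota_x$ on $B_{2R}$ with error at most $c_3/\rho$. Let $\mathcal P\subset O(3)$ be the group that permutes the $\nu_i$. If $c_3$ is small, two such charts that agree on the neighbours of $0$ differ by less than $\frac12$ everywhere, so they coincide. Charts are therefore unique up to $\mathcal P$.

*Step 1: The linear term depends only on the strain.* Label the bonds $\pm\nu_i$ at each site of $\Lambda$ by $i$. Let $S'u(\ell)$ be the linearised strain of a finitely supported displacement $u$ with $u(0)=0$.

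For small $\theta$, Lemma 4.2 applies to $\{a\ell+\theta u(\ell)\}$ with $\delta=|\theta|\max_{B_R}|S'u|+O(\theta^2)$. By invariance, $\hat F(\theta u)=\hat F(u_\theta)$ for some $u_\theta$ with $\|u_\theta\|_\infty\le C_2\rho^2\delta$. Letting $\theta\to0$ gives
$$|\hat F'(0)u|\le CA\rho^2\max_{B_R}|S'u|.$$
By Hahn–Banach there are symmetric matrices $\mathsf c(\ell)$ such that
$$\hat F'(0)u=\sum_{|\ell|<R}\mathsf c(\ell):S'u(\ell),\qquad\sum_{|\ell|<R}|\mathsf c(\ell)|\le CA\rho^2.$$

After averaging over $\mathcal P$, we may assume that $\mathsf c$ is equivariant. Then $\bar{\mathsf c}=\sum_\ell\mathsf c(\ell)$ is invariant under simultaneous permutation of its indices, so $\bar{\mathsf c}_{ij}=\alpha\delta_{ij}+\alpha'$. Testing with $u(\ell)=\ell$ on $B_{2R}$ gives $\alpha=\sigma(F)/8a$.

*Step 2: Taylor expansion.* For $x\in X_j$ let $\delta_x$ be the largest strain in $B_{2C_2R}(x)$. The displacement in the chart is $O(\rho^2\delta_x)$, so
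$$F_x-\hat F(0)=\sum_{|\ell|<R}\mathsf c(\ell):S(\iota_x\ell)+O(A\rho^6\delta_x^2).\tag{4.7}$$
By equivariance the sum does not depend on the chart. The errors add up to $O(A\rho^9\mathcal S)$.

*Step 3: Exchange of summation.* Let $X_j'$ be the set of atoms $y$ with $X\cap B_{2R}(y)\subset X_j$. Its complement also satisfies (4.6).

Let $y\in X_j'$. Every $x$ whose sum in (4.7) contains $S(y)$ has the form $\iota_y(\ell)$ with $|\ell|<R$. A chart at this $x$ is $\ell'\mapsto\iota_y(\ell\pm\ell')$, with the upper sign exactly when $\ell\in\mathbb L$. This change of chart preserves the bond labels and gives $y$ the coordinate $\mp\ell$.

The map $\ell\mapsto\mp\ell$ permutes $\Lambda\cap B_R$. Hence the total coefficient of $S(y)$ is $\bar{\mathsf c}$. Since $\sum_{ij}S(y)_{ij}=|\sum_i(y_i-y)|^2=O(|S(y)|^2)$,
$$\bar{\mathsf c}:S(y)=\alpha\operatorname{tr}S(y)+O(A\rho^2|S(y)|^2).$$

For $y\notin X_j'$, both the total coefficient and $\alpha$ are $O(A\rho^5)$. By Cauchy–Schwarz,
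$$\sum_{y\notin X_j'}|S(y)|\le C\rho^{9/2}\sqrt{\mathcal S(\mathcal S+\mathcal D)}.$$
Summing (4.7) over $x\in X_j$ completes the proof. ∎

#### 4.1.4. Site Energies without a Gap

Let $h_1=h-h_{\chi t}$. Split the electronic perturbation into terms
$$\mathbb V_x=\frac12\sum_y\Big[\big(c_x^*h_1(y-x)c_y+\text{h.c.}\big)+U(r_{xy})(n_x-4)(n_y-4)\Big],$$
where $c_x$ is the vector of annihilation operators at $x$ and spin is summed over. Put
$$\phi_1=\phi-\tfrac2\kappa t^\kappa,\qquad\psi=\tfrac2\kappa(1-\chi^\kappa)t^\kappa\ge0,\qquad\lambda=s^\kappa-s.$$
We have $\|\psi\|_*\le Cq^3e^{-0.62\kappa q}\le\tau$.

Take two copies of the electronic system, set $\mathsf m=c_1/2$, and define
$$\widetilde K=\begin{pmatrix}K&\mathsf m(1-K^2)\\ \mathsf m(1-K^2)&-K\end{pmatrix},\qquad f(z)=\sqrt{z^2+\mathsf m^2(1-z^2)^2}.$$
The eigenvalues of $\widetilde K$ are $\pm f(z)$, where $z$ runs over those of $K$. Treating $|z|\le\frac12$ and $|z|\ge\frac12$ separately gives
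$$f(z)\ge\mathsf m/2,\qquad0\le f(z)-|z|\le2\mathsf m(1-z^2)^2.\tag{4.8}$$

Let $\widetilde{\mathbb V}_x$ be the sum of $\mathbb V_x$ on the first copy and its image under $c\leftrightarrow c^*$ on the second. By (4.8) and Appendix A, for $0\le\theta\le1$ the operator
$$\widetilde{\mathbb H}_\theta=s\,\mathrm d\Gamma(\widetilde K)+\theta\sum_x\widetilde{\mathbb V}_x$$
has a unique ground state $\omega_\theta$, with a gap that is uniform in $X$. Define
$$W_x=\frac12\int_0^1\omega_\theta(\widetilde{\mathbb V}_x)\,d\theta+\sum_{y\ne x}\Big[\frac\lambda\kappa k_{xy}^\kappa+\frac12(\psi+\phi_1)(r_{xy})\Big],$$
$$\underline G(X)=s\Big[-\operatorname{Tr}f(K)+\frac1\kappa\sum_{x,y}k_{xy}^\kappa\Big]+\sum_xW_x.$$
By (TB), the site energies $W_x$ are invariant under isometries.

**Lemma 4.4 (Gapped Lower Bound).** *We have $G(X)\ge\underline G(X)$. If $X\subset a\Lambda$, then also $G(X)\le\underline G(X)+C\,\#\partial X$.*

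*Proof.* Write
$$\mathbb H=s\,\mathrm d\Gamma(K)+\sum_x\mathbb V_x+\frac12\sum_{x\ne y}\big(\tfrac2\kappa t_0^\kappa+\psi+\phi_1\big)(r_{xy})+\mathbb H_{\rm core}.$$
For each pair, $\mathbb H_{\rm core}$ contains a hopping operator of norm $2(t-\vartheta(t))$ and the repulsion $\frac2\kappa(t^\kappa-\vartheta(t)^\kappa)$. Both vanish unless $\vartheta(t)\ge2$, and then the repulsion is larger by convexity. Thus $\mathbb H_{\rm core}\ge0$, and it vanishes if $X\subset a\Lambda$.

Let $\mathcal E(\mathsf m)$ be the lowest eigenvalue of $\widetilde{\mathbb H}_1$, as a function of $\mathsf m$. At $\mathsf m=0$ the two copies decouple. They are unitarily equivalent, because $K$ is real and traceless. Hence $\frac12\mathcal E(0)$ is the lowest eigenvalue of $s\,\mathrm d\Gamma(K)+\sum_x\mathbb V_x$.

The function $\mathcal E$ is concave. It is also even, as one sees by replacing $c$ with $-c$ on the second copy. Therefore
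$$\mathcal E(\mathsf m)\le\mathcal E(0)\le\mathcal E(\mathsf m)+C\operatorname{Tr}|1-K^2|,$$
where the last term bounds the norm of the coupling. Finally, the Hellmann–Feynman formula gives
$$\mathcal E(\mathsf m)=-2s\operatorname{Tr}f(K)+\sum_x\int_0^1\omega_\theta(\widetilde{\mathbb V}_x)\,d\theta.$$
Since $t_0(r_{xy})^\kappa=(s+\lambda)k_{xy}^\kappa$, both claims follow. ∎

Define the truncated site energies $W^j_x(X)=W_x(X\cap B_{a\rho_j}(x))$.

**Lemma 4.5 (Locality).** *For every $p$ and every $\rho\ge1$,*
$$|W_x(X)-W_x(X\cap B_\rho(x))|\le C_p\rho^{-p}.\tag{4.9}$$
*If $\rho_j\ge q$, the derivatives of $\hat W^j$ up to order three are bounded on $\{\|u\|_\infty\le2c_3/\rho_j\}$ by*
$$C\tau\rho_j^{12}+C|\lambda|q^3.\tag{4.10}$$
*The second term comes only from $\frac\lambda\kappa\sum_yk_{xy}^\kappa$. Moreover, $\sigma(W^j)$ is continuous in $a$.*

*Proof.* Multiply every block of $K$, and every term of the perturbation, that joins $B_\rho(x)$ to its complement by a parameter running from $1$ to $0$. Form $\widetilde K$ from the modified $K$. By (4.8), Appendix A applies along the whole path. At its end the system decouples, and the state inside the ball is the one for $X\cap B_\rho(x)$.

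The derivative of the Hamiltonian along the path is a sum of terms on pairs $\{y,z\}$, of norm at most $Ce^{-r_{yz}}$. Each has an atom at distance at least $\rho-4$ from $x$. Apply (A.1) to the terms of $\widetilde{\mathbb V}_x$ supported in $B_{\rho/2}(x)$. The remaining terms of $\widetilde{\mathbb V}_x$ and the tails of the pair potentials are exponentially small. This proves (4.9).

The truncated system has $O(\rho_j^3)$ atoms, so the $i$th derivative of $\widetilde{\mathbb H}_\theta$ in $u$ has norm $O(q^i\rho_j^3)$. By the Riesz formula and the gap, the $i$th derivative of the ground state projection has norm $O((q\rho_j^3)^i)$. It has rank at most $2^i$, so the same bound holds in trace norm.

The derivatives of $\widetilde{\mathbb V}_x$ and of the sums of $\psi$ and $\phi_1$ are $O(\tau)$. This gives (4.10). The Riesz formula also gives continuity in $a$. ∎

By (4.9), the limit $w_*=\lim_j\hat W^j(0)$ exists.

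#### 4.1.5. The Cost of a Defective Atom

Set
$$\bar\varepsilon_x=\max_{y\in X\cap B_2(x)}\varepsilon_y,\qquad\gamma=t(r_3-\eta)^\kappa=\tau^2e^{\kappa\eta q}.$$
The energy $\gamma$ that selects diamond is much smaller than the perturbation $\tau$. The next lemma shows that the contribution of order $\tau$ is the same for all tetrahedral networks.

**Lemma 4.6 (Defect Penalty).** *There are numbers $P_x\ge0$, vanishing at regular atoms, such that*
$$W_x\ge w_*+P_x-C(\tau+|\lambda|)\bar\varepsilon_x-C\tau^2,\tag{4.11}$$
$$\mathcal A+\sum_xP_x\ge c\gamma\mathcal D.\tag{4.12}$$

*Proof. Step 1: The electronic part.* Applying (A.1) to the path $\theta\mapsto\widetilde{\mathbb H}_\theta$ gives
$$\omega_\theta(\widetilde{\mathbb V}_x)=\omega_0(\widetilde{\mathbb V}_x)+O(\tau^2).$$
Put $J=K/f(K)$. The state $\omega_0$ is quasi-free, and its restrictions to the two copies have density matrices $\frac12(1\mp J)$. These are particle–hole conjugates, so the copies contribute equally. By Wick's rule,
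$$\tfrac12\omega_0(\widetilde{\mathbb V}_x)=\operatorname{tr}h_1(0)+U(0)+\sum_y\Big[-\operatorname{tr}\big(h_1(y-x)J_{yx}\big)+\tfrac12U(r_{xy})\big(\operatorname{tr}J_{xx}\operatorname{tr}J_{yy}-\tfrac12|J_{xy}|^2\big)\Big].$$

On the spectrum of $K$ we have $|z/f(z)-z|\le C|1-z^2|$. Therefore $\sum_y|J_{xy}-K_{xy}|^2\le C\varepsilon_x^2$, and in particular $\operatorname{tr}J_{xx}=O(\varepsilon_x)$. Up to $O(\tau\varepsilon_x)$, the sum above equals
$$\sum_{y\ne x}\big[k_{xy}\zeta(r_{xy})-\tfrac14k_{xy}^2U(r_{xy})\big],\qquad\zeta(|\xi|)=\langle\hat\xi|h_1(\xi)|-\hat\xi\rangle.$$
The function $\zeta$ is radial by (TB). Lemma 4.1 now gives
$$W_x=\bar w+\frac12\sum_{y\ne x}\psi(r_{xy})+O\big((\tau+|\lambda|)\varepsilon_x+\tau^2\big),\tag{4.13}$$
with $\bar w=\operatorname{tr}h_1(0)+U(0)+4\zeta(a)-U(a)+4\lambda/\kappa$. If $\varepsilon_x>\varepsilon_0$, (4.13) holds trivially.

On $a\Lambda$, the atoms beyond second neighbours contribute $O(t(ar_3)^\kappa)=O(\tau^2)$ to the sum. Hence
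$$w_*=\bar w+6\psi(ar_2)+O(\tau^2).$$

*Step 2: The repulsion.* If $\bar\varepsilon_x>\varepsilon_0$, set $P_x=0$. Then (4.11) follows from $0\le\psi\le\tau$, and $\bar\varepsilon_x^2\ge c\gamma$.

Now suppose that $\bar\varepsilon_x\le\varepsilon_0$, decreasing $\varepsilon_0$ if necessary. Each atom $y$ bonded to $x$ is bonded to three further atoms $z$, and
$$r_{xz}=ar_2+O(\bar\varepsilon_x)\in(1.5,1.65),\qquad(z-x)\cdot\nu_{xy}=\tfrac43a+O(\bar\varepsilon_x).$$
These twelve atoms are distinct. Indeed, the second relation cannot hold for two different $y$, since $r_2|\nu_1+\nu_2|<8/3$. They contribute $6\psi(ar_2)+O(\tau\bar\varepsilon_x)$ to (4.13). For regular $x$ this proves (4.11).

If $x$ is defective, there is an atom $z\neq x$, different from these sixteen, with $r_{xz}<r_3-\eta$. Then (4.11) holds with $P_x=\frac12\psi(r_{xz})$. We have $t(r_{xz})^\kappa\ge\gamma$. If $\chi(r_{xz})^\kappa\le\frac12$, then $P_x\ge c\gamma$. Otherwise $k_{xz}^\kappa\ge c\gamma$, and Lemma 4.1 gives $\varepsilon_x^2\ge c\gamma$.

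Thus $P_x+\bar\varepsilon_x^2\ge c\gamma$ at every defective atom. Since $\sum_x\bar\varepsilon_x^2\le C\mathcal A$, (4.12) follows. ∎

### 4.2. Crystallisation

#### 4.2.1. Proof of Theorem 2.1

Let $\rho_*=\rho_{j_*}$ be the first radius $\rho_j$ exceeding $e^{\eta q/60}$. For $j>j_*$ put $F^j=W^j-W^{j-1}$.

By (4.9), $|F^j_x|\le C_p\rho_j^{-p}$ for every $p$. By (4.10), the third derivatives of $\hat F^j$ are $O(\rho_j^{12})$. Taylor's formula with step size $\rho_j^{-p/3}$ then bounds its first two derivatives on $\{\|u\|_\infty\le c_3/\rho_j\}$ by $C_p\rho_j^{12-p/3}$.

The number $\tau^{-1}$ is at most a fixed power of $\rho_*$. We may therefore choose $p$ so that, for large $q$,
$$|F_x^j|+\|D\hat F^j\|+\|D^2\hat F^j\|\le\tau^2\rho_j^{-11}\qquad(j>j_*).\tag{4.14}$$

*Step 1: The bond length.* The function
$$\Sigma(a)=\sigma(W^{j_*})+\sum_{j>j_*}\sigma(F^j)$$
is continuous, because the series converges uniformly. The term $\frac\lambda\kappa\sum_yk_{xy}^\kappa$ contributes exactly $-4q\lambda$. By (4.10) and (4.14),
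$$\Sigma(a)=-4q\lambda+O(\tau\rho_*^{13}).$$
The map $s\mapsto\lambda=s^\kappa-s$ is invertible near $s=1$, and $\tau\rho_*^{13}\to0$. For large $q$, $\Sigma$ has opposite signs at $\lambda=\pm\tau\rho_*^{13}$. We fix $a$ such that
$$\Sigma(a)=0,\qquad|\lambda|\le\tau\rho_*^{13},$$
and set $e_*=-4s\frac{\kappa-1}\kappa+w_*$.

*Step 2: Separated configurations.* Decompose
$$\sum_x(W_x-w_*)=\sum_x\big(W_x^{j_*}-\hat W^{j_*}(0)\big)+\sum_{j>j_*}\sum_x\big(F_x^j-\hat F^j(0)\big).$$
By Lemma 4.3, (4.2) and (4.14), the double sum is
$$\sum_{j>j_*}\sigma(F^j)\,\Theta+O\big(\tau^2(\mathcal A+\mathcal D)\big).$$

In the first sum, apply Lemma 4.3 with $A=C\tau\rho_*^{16}$. The atoms of $X_{j_*}$ contribute
$$\sigma(W^{j_*})\Theta+O\big(\tau\rho_*^{26}(\mathcal A+\sqrt{\mathcal A\mathcal D})\big).$$

The other atoms number at most $C\rho_*^9(\mathcal A+\mathcal D)$ and include all defective ones. By (4.14), each contributes $W_x-w_*+O(\tau^2)$. By (4.11) and Cauchy–Schwarz, their total is at least
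$$\sum_xP_x-C\tau\rho_*^{18}\sqrt{\mathcal A(\mathcal A+\mathcal D)}-C\tau^2\rho_*^9(\mathcal A+\mathcal D).$$

The multiples of $\Theta$ cancel because $\Sigma(a)=0$. Combine these estimates with Lemma 4.4, (4.1) and (4.8). Since $\tau\rho_*^{26}\to0$, Young's inequality gives
$$G(X)-e_*N\ \ge\ \frac{c_1}2\mathcal A+\sum_xP_x-C\tau^2\rho_*^{52}\mathcal D.$$
Now $\tau^2\rho_*^{52}\le C\tau^2e^{52\eta q/60}=o(\gamma)$, so (4.12) absorbs the last term. We obtain
$$G(X)-e_*N\ge c(\mathcal A+\gamma\mathcal D).$$
By (4.2) and (4.5), this is (2.2) with $c_0=c\gamma\le1$.

*Step 3: Arbitrary configurations.* Let $\mathcal C(X)$ count the atoms that have another atom at distance less than $\frac12$. We prove by induction on $N$ that every finite $X$ satisfies
$$G(X)\ge e_*N+c_0\sum_x\mathsf d_x^2+\tfrac14e^{q/2}\mathcal C(X).\tag{4.15}$$
Suppose that $X$ is not separated. Choose $x\in X$ maximising $n=\#(X\cap B_{1/2}(x))$, so that $n\ge2$. Every cube of side $\frac14$ contains at most $n$ atoms. Bounding the terms of $\mathbb H$ that involve $x$ gives
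$$G(X)-G(X\setminus\{x\})\ge-C+\sum_{y\ne x}\Big[\tfrac2\kappa t(r_{xy})^\kappa-2t(r_{xy})-Ce^{-r_{xy}}\Big].$$
The bracket is always at least $-Ce^{-r_{xy}}$, and it is at least $e^{q/2}$ if $r_{xy}<\frac12$. The difference is therefore at least $\frac n2e^{q/2}-Cn$.

Removing $x$ lowers the right side of (4.15) by at most $\frac n4e^{q/2}+Cn$. For large $q$ the induction closes, and (i) is proved.

*Step 4: The upper bound and the gap.* Let $X\subset a\Lambda$. By (4.9),
$$|W_x-w_*|\le C\big(1+\operatorname{dist}(x,a\Lambda\setminus X)\big)^{-4}\le C\sum_{y\in\partial X}(1+r_{xy})^{-4}.$$
Also $\operatorname{Tr}f(K)\ge4N-4\,\#\partial X$ and $\sum k_{xy}^\kappa\le4N$. Lemma 4.4 thus gives $G(X)\le e_*N+C\,\#\partial X$.

It remains to fix the electron number. The number of dangling hybrids is even. Let $D$ equal $+1$ on half of them, $-1$ on the other half, and $0$ on all other hybrids. Then $(K+D)^2=1$ and $\operatorname{Tr}(K+D)=0$.

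By Appendix A, $s\,\mathrm d\Gamma(K+D)+\theta\sum_x\mathbb V_x$ has a unique ground state for every $\theta\in[0,1]$. Its electron number is a continuous integer function of $\theta$, so it equals $4N$. Using the state at $\theta=1$ as a trial state gives
$$E(X)\le G(X)+2s\|\mathrm d\Gamma(D)\|\le G(X)+C\,\#\partial X.$$
This proves (ii). Finally, on $a\Lambda$ we have $K^2=1$ and $\|H-sK\|\le C\tau$, which proves (iii). ∎

From here on, constants may depend on the model unless stated otherwise.

#### 4.2.2. Proof of Corollary 2.2

For (i), use the $N$ points of $a\Lambda$ closest to the origin.

For (ii), inequality (2.2) shows that at most $C\rho^4\varepsilon^{-2}(E(X)-e_*\#X)$ atoms have $\mathsf d_x>c\varepsilon\rho^{-2}$. The other atoms are regular and mutually separated. At most $C\rho^3$ of them lie within distance $C_2\rho$ of a given exceptional atom. Lemma 4.2 applies at all remaining atoms.

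For (iii), (2.2) bounds the lower limit from below by $e_*$ plus $c_0$ times the cell average of $\mathsf d_x^2$. Equality forces $\mathsf d_x=0$ for all $x$. Lemma 4.2 with $\delta=0$ and arbitrary $\rho$ then gives $X=x+aQ\Lambda$. The converse follows from Theorem 2.1(ii). ∎

### 4.3. Point Defects

*Proof of Theorem 2.3. Step 1: Existence and the upper bound.* Theorem 2.1 gives $G^L(a\Lambda)=2L^3e_*$. Periodically remove the atom at $0$, or insert one at $-a\nu_1$. All distances remain at least $a$, so $G^L$ changes by a bounded amount, uniformly in $q$ and $L$.

Inequality (4.15) passes to the energy per cell. For large $q$, every configuration whose energy does not exceed that of this competitor is therefore separated, and it satisfies $\sum_{X\cap\Omega_L}\mathsf d_x^2\le C$. Separated periodic configurations with a given number of atoms form a compact set, on which $G^L$ is continuous. Hence a minimiser exists.

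*Step 2: The defect cannot disappear.* Suppose that $\max_x\mathsf d_x(X_L)$ is below a small constant. We show that the number of atoms per cell is then even.

Every atom has a chart of radius $10$. By connectedness of $\mathbb R^3$, the balls $B_{3/2}(x)$, $x\in X_L$, cover $\mathbb R^3$. Let $\mathsf T_x=\sum(y-x)^{\otimes3}$, summed over the neighbours $y$ of $x$. On $a\Lambda$ this tensor is non-zero and takes opposite values on the two sublattices. For $r_{xy}<4$ there is therefore a unique sign $\varsigma_{xy}$ with
$$|\mathsf T_x-\varsigma_{xy}\mathsf T_y|\le C\sum_{z\in X_L\cap B_C(x)}\mathsf d_z.\tag{4.16}$$
It equals $-1$ for neighbours.

Within a chart, $\varsigma_{xy}$ is the product of the sublattice signs of $x$ and $y$. These signs thus form a cocycle for the cover $\{B_2(x)\}$. Since $\mathbb R^3$ is simply connected, $\varsigma_{xy}=\varsigma_x\varsigma_y$ for some $\varsigma\colon X_L\to\{\pm1\}$.

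For a basic period $\mathsf p$, the product $\varsigma_x\varsigma_{x+\mathsf p}$ does not depend on $x$. Suppose that it equals $-1$. Then $\varsigma_x\mathsf T_x$ changes sign along every segment parallel to $\mathsf p$ of length $|\mathsf p|$. By (4.16) and Cauchy–Schwarz, a tube of bounded radius around such a segment carries $\sum\mathsf d_z^2\ge c/L$. The torus contains $cL^2$ disjoint tubes, which contradicts Step 1 for large $L$.

So $\varsigma$ is periodic, and the neighbour graph on the torus is bipartite and $4$-regular. It therefore has an even number of vertices. Since $2L^3+m$ is odd, (i) follows.

*Step 3: The limit.* Translate $X_L$ so that $0\in X_L$ and $\mathsf d_0(X_L)\ge c$. By separation, a subsequence converges locally to some $\overline X$. Near zero, $\mathsf d_x$ is lower semicontinuous, and only boundedly many atoms per cell have $\mathsf d_x$ above a given threshold. Hence $\sum_x\mathsf d_x(\overline X)^2<\infty$.

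If this sum vanished, $\overline X$ would be congruent to $a\Lambda$ by Lemma 4.2. Then $\mathsf d_0(X_L)\to0$, a contradiction. This proves (ii).

Let $U=0$, and let $Y$ be a finite rearrangement of $\overline X$. Make the corresponding rearrangement periodically in $X_L$ to obtain a competitor $Y_L$. In a large box, carry out these changes one cell at a time. All intermediate configurations have a common positive minimal distance, and different changes are at distance at least $cL$ from each other.

By Lemma B.1, each change away from the boundary of the box alters $G$ by $\mathcal G(Y,\overline X)+o(1)$, uniformly as $L\to\infty$. Therefore
$$0\le G^L(Y_L)-G^L(X_L)\to\mathcal G(Y,\overline X),$$
which proves (iii). ∎

## Appendix A. Weakly Interacting Fermions

We use the following stability theorem [15, Corollary 1]; see also [9].

**Fact.** *Let $X$ be finite and separated, with at most $16$ fermionic modes per atom. Let $T$ be a self-adjoint one-body operator with $\|T\|\le C$, $|T|\ge g>0$, and $T_{xy}=0$ for $r_{xy}>4$. There is $\epsilon>0$, depending only on $C$ and $g$, with the following property. If $\mathbb V_{xy}$ are even self-adjoint operators supported on $\{x,y\}$ with $\|\mathbb V_{xy}\|\le\epsilon e^{-r_{xy}}$, then*
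$$\mathbb H=\mathrm d\Gamma(T)+\sum_{x,y}\mathbb V_{xy}$$
*has a simple lowest eigenvalue, with a gap of at least $g/2$ above it.*

The result in [15] is stated on a cubic lattice and does not require translation invariance. To apply it, assign each atom to its cube in a grid of side $\frac14$, and fill the unused places with decoupled modes of energy $g$.

Consider a smooth path of such Hamiltonians, with ground state $\omega$. Suppose that $\dot{\mathbb H}=\sum\mathbb B_{yz}$, with even terms supported on $\{y,z\}$. For every even $\mathbb A$ supported on at most two atoms and every $p$,
$$|\dot\omega(\mathbb A)|\le C_p\|\mathbb A\|\sum_{y,z}\|\mathbb B_{yz}\|\big(1+\operatorname{dist}(\operatorname{supp}\mathbb A,\{y,z\})\big)^{-p}.\tag{A.1}$$

This is the standard argument of [2]. Choose a bounded, rapidly decaying function $\mathsf w$ with $\int\mathsf w(v)e^{ivz}\,dv=1/z$ for $|z|\ge g/2$. First-order perturbation theory gives
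$$\dot\omega(\mathbb A)=\int\mathsf w(v)\,\omega\big([e^{iv\mathbb H}\dot{\mathbb H}e^{-iv\mathbb H},\mathbb A]\big)\,dv.$$
The Lieb–Robinson bound [21, Theorem 3.1] gives
$$\|[e^{iv\mathbb H}\mathbb B_{yz}e^{-iv\mathbb H},\mathbb A]\|\le C\|\mathbb A\|\|\mathbb B_{yz}\|e^{C|v|-d/2},$$
where $d$ is the distance between the supports. Use this for $|v|\le d/4C$, and the decay of $\mathsf w$ for larger $|v|$, to obtain (A.1).

## Appendix B. Energy Differences without a Gap

**Lemma B.1.** *Let $U=0$ and $\mathfrak m>0$. For finite $X\ni x$ put $\mu_x(X)=G(X)-G(X\setminus\{x\})$. Then*
$$\mu_x(X)-\mu_x(X\cap B_R(x))\to0\qquad\text{as }R\to\infty,$$
*uniformly over configurations with minimal distance at least $\mathfrak m$. Consequently $\mu_x$ extends to infinite configurations of this kind and is continuous under local convergence. The difference $\mathcal G(Y,X)$ exists and is a finite signed sum of such terms.*

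*Proof.* The pair term in (2.1) decays exponentially. Let $H=H(X)$, and let $H'$ be $H(X\setminus\{x\})$ extended by zero. Both spectra lie in a fixed interval $I$. By interlacing, their eigenvalue counting functions differ by at most $4$. For every polynomial $\mathfrak p$, it follows that
$$\big|\operatorname{Tr}(\mathfrak g-\mathfrak p)(H)-\operatorname{Tr}(\mathfrak g-\mathfrak p)(H')\big|\le4\|\mathfrak g'-\mathfrak p'\|_{L^1(I)}.$$
The right side can be made arbitrarily small, so it suffices to treat polynomials.

The difference $\operatorname{Tr}\mathfrak p(H)-\operatorname{Tr}\mathfrak p(H')$ is a sum over closed paths through $x$ with at most $\deg\mathfrak p$ steps. Since $h$ decays exponentially, the paths that leave $B_R(x)$ contribute $o(1)$, uniformly in $X$.

Continuity follows by choosing $R$ so that no atom of the limiting configuration lies on $\partial B_R(x)$. ∎
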